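\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\len}{len}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Sum-of-squares lower bounds from the non-backtracking spectral gap, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a near-Ramanujan biregular graph of large girth, no fixed level of the sum-of-squares hierarchy can rule out the local statistics of a Markov process that satisfies the Kesten--Stigum inequality. We split the moment matrix into clusters, expand powers of the one-cluster part in non-backtracking walks, and bound these walks with the Ihara--Bass formula. The theorem is deterministic and extends to random graphs. On a random $d$-regular graph it shows that every fixed level has value $\frac12+(1+o_d(1))/\sqrt d$ for the maximum cut and $(2+o_d(1))/\sqrt d$ for the independence ratio. For infinitely many $d$, the limiting values are exactly the eigenvalue bounds. We also give applications to graph and hypergraph coloring.
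\end{abstract}
\maketitle

\section{Introduction}

An eigenvalue is a short certificate that a graph has no large cut and no large independent set. Suppose that the smallest adjacency eigenvalue of a $d$-regular graph is $-\lambda$. Then a cut contains at most a fraction $\frac12+\frac{\lambda}{2d}$ of the edges, and an independent set at most a fraction $\frac{\lambda}{d+\lambda}$ of the vertices. For a random regular graph, $\lambda=2\sqrt{d-1}+o(1)$ \citep{F08}, so for large $d$ these bounds are about $\frac12+1/\sqrt d$ and $2/\sqrt d$. The true values are smaller: about $\frac12+0.763/\sqrt d$ \citep{DMS17} and $2(\log d)/d$ \citep{FL92}.

The sum-of-squares (SoS) hierarchy is the standard candidate for a better certificate. Its first level, of degree two, implies the eigenvalue bounds, and each fixed level is a semidefinite program of polynomial size. It has been an open problem whether some fixed level improves their leading constants on sparse random graphs. In this paper we show that none does. The same holds on every Ramanujan graph of large girth, for example on the non-bipartite graphs of \citet{LPS88}.

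\subsection{Biregular graphs and pseudo-expectations}

Fix $d_1\ge3$ and $d_2\ge2$. A $(d_1,d_2)$-biregular graph $G$ is a bipartite graph with a set $V_1$ of $n$ \emph{variables} of degree $d_1$ and a set $V_2$ of \emph{constraints} of degree $d_2$. We regard a $d$-regular graph as a $(d,2)$-biregular graph by subdividing its edges. Let $T$ be the $(d_1,d_2)$-biregular tree and $\Gamma$ its group of part-preserving automorphisms. Every part-preserving isomorphism between finite subtrees of $T$ extends to an element of $\Gamma$. Put
\[
b=\sqrt{(d_1-1)(d_2-1)}>1 .
\]
The number of non-backtracking walks of length $\ell$ with a given first edge is $b^\ell$ up to constant factors.

Each variable $v$ carries a spin $x_v$ in a finite alphabet $\Sigma$. A function of the spins has \emph{degree at most $k$} if it is a sum of functions that each depend on at most $k$ spins. A \emph{pseudo-expectation of degree $2K$} is a linear functional $\pE$ on the functions of degree at most $2K$ such that
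\[
\pE 1=1,\qquad \pE f^2\ge0\quad\text{whenever } \deg f\le K .
\]
It restricts to a probability distribution on any $K$ spins. The degree-$2K$ SoS value of an objective is its maximum over such $\pE$.

\subsection{Earlier lower bounds}

Strong SoS lower bounds are known for constraints that support a pairwise uniform distribution \citep{KMOW17}. Cuts and colorings are not of this kind. For them the first level is understood, through the work of \citet{MS16} on cuts, \citet{BKM19} on colorings, and \citet{DMOSS19} on not-all-equal 3SAT.

For the maximum cut of a random regular graph, \citet{MRX20} obtained the sharp constant at degree four. \citet{GJJPR20} reached degree $n^{\Omega(1)}$ for the dense Sherrington--Kirkpatrick model and left the sparse problem open. For independent sets, \citet{JPRTX21} treated average degree at least $\log^2n$. \citet{KPX24} and \citet{X24} treated large constant degree, with a lower bound of order $1/(K^4\sqrt d)$ on the value at level $K$.

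Another line of work finds planted solutions that are invisible to the spectrum: equitable partitions \citep{BBKMW21} and lifts of Ramanujan graphs \citep{KY24}. These papers give evidence that the planted models are hard to detect. That evidence includes lower bounds for the local statistics hierarchy of \citet{BMR21}, at degree two in the spins. We turn the same planted models into lower bounds at every fixed degree. We are not aware of an earlier sharp bound beyond degree four for these sparse problems.

\subsection{Structure of the paper}

Our starting point is the approach of \citet{BDH22} to the spectral gap of biregular graphs. They pass to the non-backtracking matrix by the Ihara--Bass formula, subtract its two leading eigenvectors, and estimate high powers of what remains. We apply this scheme to the SoS moment matrix. Section~\ref{sec:B} gives the form of the Ihara--Bass formula that we need. Section~\ref{sec:main} states the main theorem and deduces its consequences for Markov processes and random graphs. Sections~\ref{sec:prelim} and~\ref{sec:proof} contain the proof, and Sections~\ref{sec:app1} and~\ref{sec:app2} the applications.

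Several other ideas are borrowed. Reading pseudo-moments off a planted model is the pseudo-calibration of \citet{BHKKMP19}, and pseudo-moments indexed by forests appear in \citet{K20}. The role of the Kesten--Stigum bound for low-degree functions on trees was shown by \citet{HM24}. Lemma~\ref{lem:kernel} and the power argument of Lemma~\ref{lem:one} follow the pattern of the inequality of \citet{H79}. The induction over clusters is modeled on geometric methods for many-body Schr\"odinger operators \citep{S77}.

\section{Non-backtracking matrix $B$}\label{sec:B}

The matrix $B$ is indexed by the directed edges of $G$. Its entry $B_{ef}$ is $1$ if $f$ starts where $e$ ends and is not the reverse of $e$, and is $0$ otherwise. Identify each of the two orientation classes with the edge set $E$. Let $P_i$ be the orthogonal projection of $\R^E$ that averages over the edges at each vertex of $V_i$. Then
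\[
B=\begin{pmatrix}0&d_2P_2-I\\ d_1P_1-I&0\end{pmatrix}.
\]
The indicators of the two classes span an invariant plane with eigenvalues $\pm b$. Its orthogonal complement $W_0=\1^\perp\oplus\1^\perp$ is also invariant.

\begin{definition}
$G$ is \emph{$\epsilon$-Ramanujan} if the spectral radius of $B$ on $W_0$ is at most $(1+\epsilon)\sqrt b$.
\end{definition}

\subsection{From eigenvalues to norms}

The next lemma is the Ihara--Bass formula \citep{B92} in block form. For regular graphs this form was used by \citet{LP16}.

\begin{lemma}\label{lem:IB}
Let $P_1,P_2$ be orthogonal projections on a finite-dimensional Euclidean space, and let $Y=(d_1P_1-I)(d_2P_2-I)$.
\begin{enumerate}[(i)]
\item If $Y$ has spectral radius at most $z\ge1$, then $\|Y^j\|\le(1+jd_1d_2)z^j$ for all $j\ge 0$.
\item Let $(d_1,d_2)=(d,2)$ and $\sqrt{d-1}\le z<d-1$. If all eigenvalues of $dP_1(2P_2-I)P_1$ on the range of $P_1$ have modulus at most $z+(d-1)/z$, then $Y$ has spectral radius at most $z$.
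\end{enumerate}
\end{lemma}

\begin{proof}
The space is an orthogonal sum of lines and planes invariant under both projections, and both projections have rank one on each plane \citep{Ha69}. On a plane, with $\tau=\operatorname{Tr}P_1P_2$, the characteristic polynomial of $Y$ is
\begin{equation}\label{eq:IB}
y^2-(d_1d_2\tau-d_1-d_2+2)\,y+(d_1-1)(d_2-1).
\end{equation}
For (i), put each block in unitary triangular form. Its off-diagonal entry is at most $\|Y\|\le d_1d_2$ in modulus, so that of its $j$th power is at most $jd_1d_2z^{j-1}$.

For (ii), the polynomial \eqref{eq:IB} is $y^2-\lambda y+d-1$, where $\lambda$ is one of the eigenvalues in the hypothesis. Its roots have modulus at most $z$. A line in the range of $P_1$ would give an eigenvalue $\pm d$, which is excluded. On the other lines $Y=\pm1$.
\end{proof}

The diagonal blocks of $B^2$ are $Y$ and $Y^T$. By (i), every $\epsilon$-Ramanujan graph therefore satisfies
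\begin{equation}\label{eq:powers}
\|B^\ell|_{W_0}\|\le C(\ell+1)(1+\epsilon)^\ell\, b^{\ell/2}\qquad(\ell\ge0),
\end{equation}
where $C$ depends only on $d_1,d_2$.

If $G$ is the subdivision of a $d$-regular graph $H$, the operator in (ii) is the adjacency matrix of $H$. So $G$ is $o(1)$-Ramanujan when the nontrivial eigenvalues of $H$ have modulus at most $2\sqrt{d-1}+o(1)$.

By a \emph{random graph} we mean a uniform simple $(d_1,d_2)$-biregular graph if $d_2\ge3$, and the subdivision of a uniform simple $d_1$-regular graph if $d_2=2$. We quote the following result.

\begin{theorem}[\citet{BDH22} for $d_2\ge3$; \citet{F08} for $d_2=2$]\label{thm:gap}
For every $\epsilon>0$, a random graph is $\epsilon$-Ramanujan with probability tending to one as $n\to\infty$.
\end{theorem}

\section{Main result}\label{sec:main}

For a finite set $S$ of vertices of $T$, let $\St(S)$ be the smallest subtree containing $S$, and let $\len(S)$ be its number of edges. A \emph{process} is a $\Gamma$-invariant law $\mu$ of the spins on the variables of $T$.

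\begin{definition}
A process is \emph{tempered} if there are $\theta_0<b^{-1/2}$ and constants $C_m$ such that the joint cumulant of $f_1(x_{v_1}),\dots,f_m(x_{v_m})$ has modulus at most $C_m\theta_0^{\len(v_1,\dots,v_m)}$, for all distinct variables $v_i$ and all functions $|f_i|\le1$.
\end{definition}

A degree-$2K$ pseudo-expectation on $G$ \emph{$(r,\delta)$-matches $\mu$ at a variable $v$} if the ball of radius $r$ around $v$ is a tree and
\[
|\pE f-\E_\mu f|\le\delta\|f\|_\infty
\]
for every $f$ that depends on at most $2K$ spins of this ball. Here the ball is identified with a ball of $T$.

\begin{theorem}\label{thm:main}
Let $\mu$ be tempered, and let $K,r\ge1$ and $\delta>0$. There are $\epsilon>0$ and $g$ such that every $\epsilon$-Ramanujan graph of girth at least $g$ has a pseudo-expectation of degree $2K$ that $(r,\delta)$-matches $\mu$ at every variable.
\end{theorem}

Our examples are \emph{Markov processes}, which have hidden states on the edges of $T$. Let $\pi$ be a positive probability vector on a finite set $\cS$. For $i=1,2$, let $\nu_i$ be an exchangeable law on $\cS^{d_i}$ with marginals $\pi$. Each state determines a spin, and we require that the $d_1$ states of a sample from $\nu_1$ determine the same spin.

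Draw the state of one edge from $\pi$ and proceed outwards. At each new vertex of $V_i$, draw the remaining states from $\nu_i$ conditioned on the known one. The resulting spins form a process. Let $\Phi_i(s,s')=\nu_i(s_2=s'\mid s_1=s)$. The inequality of \citet{KS66} for this process is
\begin{equation}\label{eq:KS}
\text{the spectral radius of $\Phi_1\Phi_2$ on the functions of $\pi$-mean zero is at most $1/b$.}
\end{equation}

\begin{theorem}[Lower bound up to the Kesten--Stigum threshold]\label{thm:KS}
Let $\mu$ be a Markov process satisfying \eqref{eq:KS}, and let $K,r\ge1$ and $\delta>0$.
\begin{enumerate}[(i)]
\item The conclusion of Theorem~\ref{thm:main} holds for $\mu$.
\item With probability tending to one, a random graph has a pseudo-expectation of degree $2K$ that $(r,\delta)$-matches $\mu$ at all but $o(n)$ variables.
\end{enumerate}
\end{theorem}

\begin{remark}
These theorems have two limitations. We give no useful bound on $\epsilon$ and $g$ in terms of $K$, so we do not reach degree $n^{\Omega(1)}$. Also, constraints that hold almost surely under $\mu$ are only satisfied up to $\delta$. This can be repaired for independent sets, but we do not treat exact colorability.
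\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:KS} from Theorem~\ref{thm:main}]
(i) Replace $\nu_2$ by $(1-\eta)\nu_2+\eta\pi^{\otimes d_2}$. This multiplies $\Phi_2$ by $1-\eta$ on functions of mean zero, and the finite marginals converge to those of $\mu$ as $\eta\to0$. So we may assume that the spectral radius in \eqref{eq:KS} is less than $\theta_0^2$ for some $\theta_0<b^{-1/2}$. We show that $\mu$ is then tempered.

Let $v_1,\dots,v_m$ be distinct variables, $m\ge2$. Cut $\St(v_1,\dots,v_m)$ at the $v_i$ and at its branch points, which we call nodes. This leaves at most $2m$ paths. The states $s,s'$ of the first and last edge of a path $P$ have joint law
\[
\pi(s)\pi(s')\bigl(1+\theta_0^{|P|}E_P(s,s')\bigr),
\]
where $E_P$ is bounded independently of $P$ and has $\pi$-mean zero in each argument. By the Markov property, the joint law of all these end states is
\[
\prod_{\text{nodes }z}\nu_z\ \prod_P(1+t_PE_P),\qquad t_P=\theta_0^{|P|},
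\]
where $\nu_z$ is the appropriate marginal of $\nu_1$ or $\nu_2$.

Now let the $t_P$ be indeterminates. The total mass is still one, as we see by summing from the leaves inwards. The joint cumulant is a polynomial in the $t_P$ whose degree and coefficients are bounded in terms of $m$ and $\mu$. If some $t_P$ is zero, the two sides of $P$ are independent and the cumulant vanishes. So the polynomial is divisible by $\prod_Pt_P$, and its value at $t_P=\theta_0^{|P|}$ is at most $C_m\theta_0^{\len(v_1,\dots,v_m)}$ in modulus.

(ii) Take $\epsilon$ and $g\ge6$ from (i). Use the configuration model, in which a uniform permutation matches the half-edges at variables to those at constraints. The numbers of short cycles are asymptotically independent Poisson variables \citep{Bo01,DJ16}, so the girth is at least $g$ with probability bounded away from zero. By Theorem~\ref{thm:gap}, the set of outcomes to which (i) applies also has probability bounded away from zero.

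By concentration of measure on the symmetric group \citep{M79}, the permutation then differs from an element of this set in at most $n^{2/3}$ positions, with probability tending to one. Use the pseudo-expectation of that nearby graph. The two graphs have the same $r$-ball at all but $O(n^{2/3})$ variables. Finally, a random graph is the configuration model conditioned on an event of probability bounded away from zero.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

From now on $K$ is fixed, and constants never depend on $G$. We say that a statement holds \emph{for good $G$} if there are $\epsilon>0$ and $g$ such that it holds for all $\epsilon$-Ramanujan graphs of girth at least $g$. Good graphs are connected, since otherwise $b$ is an eigenvalue of $B$ on $W_0$.

\subsection{Configurations and cumulant families}

Let $\varphi_0=1,\varphi_1,\dots,\varphi_{|\Sigma|-1}$ be an orthonormal basis for the uniform measure on $\Sigma$. A \emph{configuration} $\alpha$ is a finite set of variables, each with a label $\alpha(v)\in\{1,\dots,|\Sigma|-1\}$. Size, diameter, distance, $\St$ and $\len$ refer to the underlying set. The monomials $x^\alpha=\prod_{v\in\alpha}\varphi_{\alpha(v)}(x_v)$ with $|\alpha|\le k$ form a basis of the functions of degree at most $k$.

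If the girth of $G$ exceeds $4R$, its balls of radius $R$ are isometric to balls of $T$. A configuration of diameter at most $R$ then lifts to $T$, and we call the $\Gamma$-orbit of the lift its \emph{type}.

A \emph{cumulant family} is a $\Gamma$-invariant real function $\kappa$ on the configurations in $T$ with $1\le|\alpha|\le2K$. It defines a linear functional on functions of degree at most $2K$ by $\E_\kappa1=1$ and
\[
\E_\kappa x^\alpha=\sum_{\text{partitions }\mathcal P\text{ of }\alpha}\ \prod_{\omega\in\mathcal P}\kappa(\omega).
\]
If $\kappa$ consists of the cumulants of a process, then $\E_\kappa$ is its expectation.

The family has \emph{range} $L\ge1$ if it vanishes on configurations of diameter greater than $L$. In that case it is also defined on every $G$ of girth greater than $4L$: use the type if the diameter is at most $L$, and the value zero otherwise. The same formula defines $\E_\kappa$ on $G$. Our pseudo-expectation will be of this form.

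\subsection{The moment matrix}

We replace monomials by Wick products \citep{GS86}. Let $s_v,t_v$ be commuting indeterminates with $s_v^2=t_v^2=0$. For configurations $\alpha,\beta$ of size at most $K$, put
\[
F(s)=\prod_{v\in\alpha}\bigl(1+s_v\varphi_{\alpha(v)}(x_v)\bigr),\qquad
F'(t)=\prod_{v\in\beta}\bigl(1+t_v\varphi_{\beta(v)}(x_v)\bigr).
\]
Let $w_\alpha$ be the coefficient of $s^\alpha=\prod_{v\in\alpha}s_v$ in $F(s)/\E_\kappa F(s)$. Then $w_\alpha$ is $x^\alpha$ plus terms of lower degree, and $\E_\kappa w_\alpha=0$ for $\alpha\neq\emptyset$. Define the \emph{moment matrix}
\[
M^\kappa(\alpha,\beta)=\E_\kappa[w_\alpha w_\beta],\qquad 1\le|\alpha|,|\beta|\le K .
\]
We write $M_T^\kappa$ or $M_G^\kappa$ according to the graph. The functional $\E_\kappa$ is a pseudo-expectation on $G$ if and only if $M_G^\kappa\succeq0$.

Define joint cumulants $\chi$ by
\[
\log\E_\kappa[F(s)F'(t)]=\sum_{\gamma\subseteq\alpha,\ \gamma'\subseteq\beta}\chi(\gamma,\gamma')s^\gamma t^{\gamma'}.
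\]
If $\gamma,\gamma'$ are disjoint and not both empty, then $\chi(\gamma,\gamma')=\kappa(\gamma\cup\gamma')$. Dividing by $\E_\kappa F\cdot\E_\kappa F'$ removes the terms with $\gamma$ or $\gamma'$ empty. Hence
\begin{equation}\label{eq:wick}
M^\kappa(\alpha,\beta)=\sum\prod_i\chi(\gamma_i,\gamma_i'),
\end{equation}
where the sum is over the partitions of the disjoint union $\alpha\sqcup\beta$ into blocks $\gamma_i\sqcup\gamma_i'$ with both $\gamma_i\subseteq\alpha$ and $\gamma'_i\subseteq\beta$ nonempty.

\begin{lemma}\label{lem:connected}
Let $S$ be the set of variables that occur in $\gamma$ or $\gamma'$. Then $\chi(\gamma,\gamma')$ is a polynomial in the values $\kappa(\omega)$ with $\omega$ supported in $S$. Its degree, number of terms and coefficients are bounded in terms of $K$ and $\Sigma$. For every partition of $S$ into two nonempty parts, each of its monomials has a factor $\kappa(\omega)$ with $\omega$ meeting both parts.
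\end{lemma}

\begin{proof}
Expand each product $\varphi_a\varphi_{a'}$ in the basis, apply the definition of $\E_\kappa$, and expand the logarithm, which is a finite sum. This gives the polynomial, and up to renaming variables there are only finitely many such polynomials. Regard the $\kappa(\omega)$ as indeterminates, and set to zero those with $\omega$ meeting both parts. Then the generating function on $S$ factors over the two parts. Its logarithm has no term involving both, so the polynomial becomes zero.
\end{proof}

Suppose that $\kappa$ has range $L$, and put $L'=2KL$. By Lemma~\ref{lem:connected}, $\chi(\gamma,\gamma')=0$ when $S$ has diameter greater than $L'$. So \eqref{eq:wick} gives the following, on $T$ and on $G$.
\begin{enumerate}[(M1)]
\item $M^\kappa(\alpha,\beta)=0$ unless $\alpha$ and $\beta$ are within Hausdorff distance $L'$. Each row therefore has a bounded number of nonzero entries, which are bounded. Thus $\|M^\kappa\|$ is bounded independently of $G$.
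\item If $\alpha=\bigcup\alpha_i$ and $\beta=\bigcup\beta_i$, and the sets $\alpha_i\cup\beta_i$ are at mutual distances greater than $L'$, then $M^\kappa(\alpha,\beta)=\prod_iM^\kappa(\alpha_i,\beta_i)$.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Outline}

Fix $\theta$ with $\max(\theta_0,1/b)<\theta<b^{-1/2}$, and give cumulant families the norm
\[
\|\kappa\|_\theta=\sup_\alpha|\kappa(\alpha)|\,\theta^{-\len(\alpha)}.
\]
After a little noise is added to $\mu$, its moment matrix on $T$ is strictly positive. This survives perturbations that are small in $\|\cdot\|_\theta$, in particular truncation to a finite range.

We transfer positivity to $G$ by induction on the size $k$ of the configurations. On configurations with several distant clusters, the moment matrix is a tensor power of matrices already known to be positive. On single clusters, we expand its powers in non-backtracking walks and use \eqref{eq:powers}. This leaves a space of bounded dimension, which comes from the leading eigenvectors of $B$.

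On that space the matrix may really be negative. We correct it by adding a cumulant of order $2k$ along very long paths. Paths of length $\ell$ have weight about $b^\ell$ on the leading eigenvectors but only $b^{\ell/2}$ elsewhere. So the correction can be large where it is needed and negligible on the tree.

\subsection{Bounds on the tree}

We use the bound $\|A\|^2\le(\text{largest row sum})(\text{largest column sum})$ for nonnegative kernels. We also use that entrywise domination by a nonnegative kernel implies domination in norm.

\begin{lemma}\label{lem:kernel}
For $1\le i,j\le K$, the kernel $\theta^{\len(u\cup v)}$, indexed by $i$-tuples $u$ and $j$-tuples $v$ of variables of $T$, is a bounded operator on $\ell^2$.
\end{lemma}

\begin{proof}
The tree $\St(u\cup v)$ with its marked points is a subdivision of one of boundedly many trees. So there are at most $C(t+1)^C$ orbits of pairs $(u,v)$ with $\len(u\cup v)=t$. Since $\theta\sqrt b<1$, it suffices to show that the indicator of each orbit has norm at most $C(t+1)b^{t/2}$.

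Put $s=\len(u)$ and $s'=\len(v)$. Given $u$, the rest of $\St(u\cup v)$ is a union of at most $K$ paths of total length $t-s$. The row sums are thus at most $Cb^{t-s}$, and likewise the column sums are at most $Cb^{t-s'}$. If $\St(u)$ and $\St(v)$ intersect, then $t\le s+s'$ and the norm is at most $Cb^{t/2}$.

Otherwise they are joined by a path of length $\ell=t-s-s'$, from $z\in\St(u)$ to $z'\in\St(v)$. The indicator is then dominated by $RA_\ell R'^T$. Here $A_\ell$ is the distance-$\ell$ matrix of $T$, and $R,R'$ are the indicators of the orbits of $(u,z)$ and $(v,z')$. The row sums of $R$ are at most $1$ and its column sums at most $Cb^s$. So $\|R\|\le Cb^{s/2}$, and likewise $\|R'\|\le Cb^{s'/2}$.

Finally, orient $T$ towards an end, and let $U(z,z')=1$ when $z'$ is the parent of $z$. Then $\|U^h\|\le Cb^{h/2}$, and $A_\ell$ is dominated by $\sum_{h=0}^\ell U^h(U^T)^{\ell-h}$. Hence $\|A_\ell\|\le C(\ell+1)b^{\ell/2}$.
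\end{proof}

\begin{lemma}\label{lem:lip}
The map $\kappa\mapsto M_T^\kappa$ is bounded and Lipschitz, from any bounded set in $\|\cdot\|_\theta$ to the operator norm.
\end{lemma}

\begin{proof}
Each edge of $\St(S)$ splits $S$ into two parts. By Lemma~\ref{lem:connected}, every monomial $\prod_i\kappa(\omega_i)$ of $\chi(\gamma,\gamma')$ therefore has $\sum_i\len(\omega_i)\ge\len(S)$. It follows that
\[
|\chi^\kappa(\gamma,\gamma')|\le C\theta^{\len(S)},\qquad
|\chi^\kappa(\gamma,\gamma')-\chi^{\kappa'}(\gamma,\gamma')|\le C\|\kappa-\kappa'\|_\theta\,\theta^{\len(S)}.
\]
Order the variables of $T$, so that configurations become labeled tuples. In \eqref{eq:wick} there are boundedly many choices of the sizes, the labels and the partition of the positions. For each choice, the corresponding term is dominated by a constant times a submatrix of a tensor product of the kernels of Lemma~\ref{lem:kernel}. The same holds for the difference of two such terms, with the extra factor $\|\kappa-\kappa'\|_\theta$.
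\end{proof}

Let $\mu_\eta$ be obtained from $\mu$ by replacing each spin, independently with probability $\eta>0$, by a uniform one. Let $\kappa_*$ be its cumulant family. The noise multiplies the moment of $x^\alpha$, and hence the cumulant of $\alpha$, by $(1-\eta)^{|\alpha|}$. So $|\kappa_*(\alpha)|\le C\theta_0^{\len(\alpha)}$.

\begin{lemma}\label{lem:strict}
There is $c_0>0$ such that $M_T^{\kappa_*}\succeq c_0I$.
\end{lemma}

\begin{proof}
Let $f$ be finitely supported, and let $f_j$ be its restriction to configurations of size $j$. Put $p_j=\sum_{|\alpha|\le j}f(\alpha)w_\alpha$. Condition on the original spins and on the set of replaced variables, and expand $p_j$ in the replaced spins. If $|\alpha|=j$ and all variables of $\alpha$ were replaced, the coefficient of $x^\alpha$ is $f(\alpha)$. By orthonormality, $\E p_j^2\ge\eta^j\|f_j\|^2$.

Lemma~\ref{lem:lip} gives $\|p_j-p_{j-1}\|_{L^2}\le C\|f_j\|$, and so $\|p_{j-1}\|_{L^2}\le(1+C\eta^{-j/2})\|p_j\|_{L^2}$. Descending from $j=K$, we get $\|f_j\|^2\le C'\,\E p_K^2$ for all $j$. Since $\E p_K^2=\langle f,M_T^{\kappa_*}f\rangle$, the lemma follows.
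\end{proof}

\subsection{One cluster}

For the next three subsections, fix $1\le k\le K$, a family $\kappa$ of range $L$, and $0<c\le1$ such that
\begin{equation}\label{eq:hyp}
M_T^\kappa\succeq2cI,\qquad M_G^\kappa\succeq cI\ \text{ on configurations of size less than $k$, for good $G$.}
\end{equation}
The second condition is empty if $k=1$. Let $M$ be the restriction of $M_G^\kappa$ to configurations of size at most $k$, and let $\Lambda$ be a bound on $\|M\|$ from (M1).

Let $\cC_D$ be the set of configurations with $1\le|\alpha|\le k$ and diameter at most $D$. Let $\Pi_D$ be the orthogonal projection onto the functions that are supported in $\cC_D(G)$ and constant on each type.

\begin{lemma}\label{lem:one}
Fix $D$. For good $G$, every $f$ supported in $\cC_D(G)$ with $\Pi_Df=0$ satisfies $\langle f,Mf\rangle\ge c\|f\|^2$.
\end{lemma}

\begin{proof}
Let $Y$ be the restriction of $M_T^\kappa$ to $\cC_D(T)$. Put $Z=\|Y\|I-Y$ and $\zeta=\|Y\|-2c$, so that $\|Z\|\le\zeta$.

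Fix a covering map $T\to G$. Consider $\Gamma$-invariant kernels $A$ of finite range, indexed by $\cC_D(T)$ or by directed edges. Each has a push-forward $A_G(i,j)=\sum_{\tilde\jmath}A(\tilde\imath,\tilde\jmath)$, where $\tilde\imath$ is one lift of $i$ and the sum is over all lifts of $j$. Push-forward respects products and transposes, and does not increase absolute row sums. If the girth is large, $Y_G$ is the restriction of $M$ to $\cC_D(G)$. The symmetric matrix $Z_G$ preserves the functions that are constant on types, and hence their orthogonal complement.

We expand $Z^p$ for $p\ge1$. Let $N_p$ be the part of $Z^p$ on pairs $(\alpha,\beta)$ for which $\St(\alpha)$ and $\St(\beta)$ intersect. It has a bounded number of entries in each row and column, each at most $\zeta^p$ in modulus. So $\|(N_p)_G\|\le C\zeta^p$.

For any other pair, the two subtrees are joined by a path of length $\ell\ge1$. By (M1), $Z^p(\alpha,\beta)=0$ if $\ell>pL'$. Let $e$ be the edge of this path that leaves $\St(\alpha)$, and $e'$ the edge of the reversed path that leaves $\St(\beta)$. The orbit of $(\alpha,\beta)$ is determined by $\ell$ and by the orbits $a$ of $(\alpha,e)$ and $a'$ of $(\beta,e')$. There are finitely many such orbits $a$, and their indicator kernels $U_a$ have bounded row and column sums. With $J$ the reversal of directed edges, we obtain
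\begin{equation}\label{eq:expand}
Z^p=N_p+\sum_{\ell=1}^{pL'}\sum_{a,a'}z_{a,a',\ell}\;U_aB^{\ell-1}JU_{a'}^T .
\end{equation}
Indeed, on $T$ the kernel $U_aB^{\ell-1}JU_{a'}^T$ is exactly the indicator of the orbit $(a,a',\ell)$. If that orbit is empty, we set $z_{a,a',\ell}=0$.

To bound the coefficients, fix $(\alpha,e)$ in the orbit $a$. Each non-backtracking path of length $\ell$ starting with $e$ leads to a different $\beta$ with $Z^p(\alpha,\beta)=z_{a,a',\ell}$. There are at least $b^\ell/C$ such paths, and a row of $Z^p$ has norm at most $\zeta^p$. Hence
\[
|z_{a,a',\ell}|\le C\zeta^pb^{-\ell/2}.
\]

Push \eqref{eq:expand} forward to $G$ and apply it to $f$. The vector $(U_{a'})_G^Tf$ is supported on one orientation class. Its sum is zero, because $(U_{a'})_G\1$ is constant on types. So it lies in $W_0$, as does its reversal. By \eqref{eq:powers},
\[
\|Z_G^pf\|\le C\zeta^p\Bigl(1+\sum_{\ell\le pL'}\ell(1+\epsilon)^\ell\Bigr)\|f\|\le C'p^2(1+\epsilon)^{pL'}\zeta^p\|f\|,
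\]
with $C'$ independent of $p$. Take $p$th roots and let $p\to\infty$. On the complement of the functions constant on types, $Z_G$ has norm at most $(1+\epsilon)^{L'}\zeta$. For small $\epsilon$ this is at most $\|Y\|-c$, which proves the lemma.
\end{proof}

\subsection{Several clusters}

\begin{lemma}\label{lem:several}
There is $D$ such that, for good $G$, every $f$ with $\Pi_Df=0$ satisfies $\langle f,Mf\rangle\ge\frac12c^k\|f\|^2$.
\end{lemma}

\begin{proof}
Let $N$ be a large constant and $D=5KL'N$. For $1\le j\le N$ put $r_j=5L'j$. Call $\alpha$ \emph{$j$-clean} if no distance between two of its points lies in $(r_j-2L',r_j+2L']$. These intervals are disjoint, so $\alpha$ fails to be $j$-clean for at most $K^2$ values of $j$. We can thus choose $j$ so that the restriction $h$ of $f$ to $j$-clean configurations satisfies $\|f-h\|^2\le K^2\|f\|^2/N$. We will show that
\begin{equation}\label{eq:clean}
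\langle h,Mh\rangle\ge c^k\|h\|^2 .
\end{equation}
The lemma follows for large $N$, since $|\langle f,Mf\rangle-\langle h,Mh\rangle|\le2\Lambda\|f\|\|f-h\|$.

The \emph{clusters} of a $j$-clean configuration are its connected components when points at distance at most $r_j$ are joined. Each cluster is connected by steps of length at most $r_j-2L'$. Different clusters are more than $r_j+2L'$ apart. Suppose that two $j$-clean configurations are within Hausdorff distance $L'$. Then there is a unique bijection between their clusters under which corresponding clusters are within Hausdorff distance $L'$.

By (M1), $M(\alpha,\beta)$ therefore vanishes for $j$-clean $\alpha,\beta$ with different numbers of clusters. If both have $m$ clusters, (M1) and (M2) give
\begin{equation}\label{eq:perm}
M(\alpha,\beta)=\sum_{\sigma\in S_m}\prod_{i=1}^mM(\alpha_i,\beta_{\sigma(i)}),
\end{equation}
where at most one term is nonzero. So it suffices to prove \eqref{eq:clean} for the restriction $h_m$ of $h$ to configurations with $m$ clusters.

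The function $h_1$ is the restriction of $f$ to a union of types in $\cC_D(G)$. Thus $\Pi_Dh_1=0$, and Lemma~\ref{lem:one} applies.

If $m\ge2$, all clusters have size less than $k$. Let $M_<$ be the restriction of $M$ to those sizes. Define $H(\alpha_1,\dots,\alpha_m)=h_m(\alpha)$ if the $\alpha_i$ are the clusters of $\alpha$ in some order, and $H=0$ otherwise. By \eqref{eq:perm} and \eqref{eq:hyp},
\[
m!\,\langle h_m,Mh_m\rangle=\langle H,M_<^{\otimes m}H\rangle\ge c^m\|H\|^2=m!\,c^m\|h_m\|^2 .
\]
Since $m\le k$ and $c\le1$, this proves \eqref{eq:clean}.
\end{proof}

\subsection{The leading eigenvectors}

It remains to deal with functions that are constant on types. We first show that only types of size exactly $k$ matter. Let $\Pi_D^{(k)}$ be the part of $\Pi_D$ that acts on these types.

\begin{lemma}\label{lem:finite}
There are $D'$ and $t>0$ such that $M+t\,\Pi^{(k)}_{D'}\succeq\frac14c^kI$ for good $G$.
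\end{lemma}

\begin{proof}
Take $D$ from Lemma~\ref{lem:several} and a large constant $N$. Put $Q_j=\Pi_{D+2L'j}$ and $D'=D+2L'N$. These projections increase with $j$. Given $f$, choose $0\le j<N$ with $\|(Q_{j+1}-Q_j)f\|^2\le\|f\|^2/N$. Write $f=u+h$ with $u=Q_jf$.

By (M1) and $\Gamma$-invariance, $Mu$ lies in the range of $Q_{j+1}$ when the girth is large. Hence
\[
|\langle Mu,h\rangle|=|\langle Mu,(Q_{j+1}-Q_j)f\rangle|\le\Lambda\|f\|^2/\sqrt N .
\]
Since $\Pi_Dh=0$, Lemma~\ref{lem:several} gives $\langle h,Mh\rangle\ge\frac12c^k\|h\|^2$. Finally, split $u=u_<+u_k$ according to size. By \eqref{eq:hyp},
\[
\langle u,Mu\rangle\ge c\|u_<\|^2-2\Lambda\|u_<\|\|u_k\|-\Lambda\|u_k\|^2\ge\tfrac c2\|u\|^2-t\|u_k\|^2,
\]
with $t=2\Lambda^2/c+\Lambda+c/2$. Also $\|u_k\|\le\|\Pi^{(k)}_{D'}f\|$. Add these estimates and take $N$ large.
\end{proof}

The next lemma realizes the added term by a change of cumulants.

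\begin{lemma}\label{lem:correct}
For every $\delta'>0$ there is a family $\kappa'$ of finite range with $\|\kappa'-\kappa\|_\theta\le\delta'$ such that, for good $G$, we have $M_G^{\kappa'}\succeq\frac18c^kI$ on configurations of size at most $k$.
\end{lemma}

\begin{proof}
Let $\ell>3D'$ be a large even integer. Let $\bar A_\ell$ be the matrix that counts non-backtracking walks of length $\ell$ between variables, divided by its row sum, which is of order $b^\ell$. On $G$, the counting matrix is $B^{\ell-1}$ multiplied on each side by a vertex--edge incidence matrix. So \eqref{eq:powers} gives
\begin{equation}\label{eq:mix}
\bigl\|\bar A_\ell-\tfrac1n\1\1^T\bigr\|\le C\ell(1+\epsilon)^\ell b^{-\ell/2}.
\end{equation}
This tends to zero as $\ell\to\infty$, uniformly over $1+\epsilon\le b^{1/4}$.

Let $\tau$ range over the types of size $k$ and diameter at most $D'$. Put $R_\tau(v,\alpha)=1$ if $\alpha$ has type $\tau$ and contains $v$, and $R_\tau(v,\alpha)=0$ otherwise. Let $N_\tau$ be the row sum of $R_\tau$. On $T$ and on $G$, define
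\[
F_\ell=t\sum_\tau\frac{R_\tau^T\bar A_\ell R_\tau}{kN_\tau}.
\]
The graph $G$ has $nN_\tau/k$ configurations of type $\tau$. Replacing $\bar A_\ell$ by $\frac1n\1\1^T$ therefore turns $F_\ell$ into $t\Pi_{D'}^{(k)}$. By \eqref{eq:mix}, $\|F_\ell-t\Pi^{(k)}_{D'}\|\to0$ as $\ell\to\infty$, uniformly in $G$.

Suppose that $F_\ell(\alpha,\beta)\neq0$ on $T$. Then $\alpha$ and $\beta$ are at distance at least $\ell-2D'>D'$, so their union determines the pair $\{\alpha,\beta\}$. Define $\Delta(\alpha\cup\beta)=F_\ell(\alpha,\beta)$ for these pairs, let $\Delta$ vanish elsewhere, and put $\kappa'=\kappa+\Delta$. The family $\Delta$ has range $\ell+2D'$. Its values are at most $Cb^{-\ell}$, and its support has $\len\le\ell+2kD'$. Thus
\[
\|\Delta\|_\theta\le C(b\theta)^{-\ell},
\]
which tends to zero because $\theta>1/b$.

Now let the girth exceed $4(\ell+2D')$, and let $|\alpha'|,|\beta'|\le k$. Since $\Delta$ is supported on size $2k$, it affects only the one-block term of \eqref{eq:wick}, and only when $\alpha',\beta'$ are disjoint and of size $k$. That term changes by $\Delta(\alpha'\cup\beta')$. So on these sizes
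\[
M_G^{\kappa'}=M+F_\ell+F_\ell',
\]
where $F_\ell'$ collects the entries with $\alpha'\cup\beta'=\alpha\cup\beta$ as above but $\{\alpha',\beta'\}\ne\{\alpha,\beta\}$. For such an entry, $\alpha'$ meets both $\alpha$ and $\beta$, so all of $\beta'$ lies within distance $D'$ of $\alpha'$. The number of nonzero entries in a row of the symmetric matrix $F_\ell'$ is thus bounded independently of $\ell$, and $\|F_\ell'\|\le Cb^{-\ell}$. For large $\ell$, the claim follows from Lemma~\ref{lem:finite}.
\end{proof}

\subsection{Proof of the main result, Theorem~\ref{thm:main}}

Take $\eta=\min(1,\delta/(8K))$. For every $f$ depending on at most $2K$ spins, the expectations under $\mu$ and $\mu_\eta$ differ by at most $\frac\delta2\|f\|_\infty$. By Lemmas~\ref{lem:lip} and~\ref{lem:strict}, there is $\delta_0>0$ such that $\|\kappa-\kappa_*\|_\theta\le\delta_0$ implies $M_T^\kappa\succeq\frac12c_0I$. After decreasing $\delta_0$, it also implies $|\E_\kappa f-\E_{\mu_\eta}f|\le\frac\delta2\|f\|_\infty$ for the same functions $f$.

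Let $\kappa_0$ be the truncation of $\kappa_*$ to a finite range. Since $\theta_0<\theta$, we can choose the range so that $\|\kappa_0-\kappa_*\|_\theta\le\delta_0/(K+1)$. For $k=1,\dots,K$, obtain $\kappa_k$ from $\kappa_{k-1}$ by Lemma~\ref{lem:correct} with $\delta'=\delta_0/(K+1)$. At each step \eqref{eq:hyp} holds for some $c>0$. Its first part holds because all the families are within $\delta_0$ of $\kappa_*$, and its second part comes from the previous step.

For good $G$ we get $M_G^{\kappa_K}\succeq0$, so $\E_{\kappa_K}$ is a pseudo-expectation of degree $2K$. If the girth is large, its values on a ball of radius $r$ are the same as on $T$. It therefore $(r,\delta)$-matches $\mu$ at every variable. \qed

\section{Application: Cuts, independent sets and colorings}\label{sec:app1}

Fix $d\ge3$. In this section $H$ is a $d$-regular graph on $n\to\infty$ vertices, of one of two kinds:
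\begin{itemize}
\item a uniformly random graph, in which case statements hold with probability tending to one;
\item any graph with girth tending to infinity whose nontrivial eigenvalues have modulus at most $2\sqrt{d-1}+o(1)$.
\end{itemize}

Let $Q$ be a nonnegative integer matrix indexed by $\Sigma$, with row sums $d$. Suppose that $p_aQ_{aa'}=p_{a'}Q_{a'a}$ for a positive probability vector $p$. We think of a coloring in which each vertex of color $a$ has exactly $Q_{aa'}$ neighbors of color $a'$. For example, $Q$ may be the adjacency matrix of a $d$-regular graph, and the coloring a covering map onto it.

\begin{theorem}\label{thm:Q}
Suppose that the eigenvalues of $Q$ on the functions of $p$-mean zero have modulus at most $2\sqrt{d-1}$. For all $K\ge2$ and $\delta>0$, and for large $n$, the graph $H$ has a pseudo-expectation of degree $2K$ under which, for all $a,a'$, the fraction of directed edges with colors $(a,a')$ is within $\delta$ of $p_aQ_{aa'}/d$.
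\end{theorem}

\begin{proof}
An edge of the subdivided tree is a half-edge of the $d$-regular tree. Its state is a pair $(a,a')$ with $Q_{aa'}>0$, giving the colors of its own and of the opposite endpoint. Put $\pi(a,a')=p_aQ_{aa'}/d$. To sample from $\nu_1$, draw $a$ from $p$ and list $Q_{aa'}$ copies of each $(a,a')$ in random order. To sample from $\nu_2$, draw a state from $\pi$ and pair it with its reverse.

On $L^2(\pi)$, let $P_1$ be the conditional expectation given $a$, and let $P_2$ be the projection onto the functions invariant under reversal. Then $\Phi_1=(dP_1-I)/(d-1)$ and $\Phi_2=2P_2-I$, and $dP_1(2P_2-I)P_1$ acts on the range of $P_1$ as $Q$. Apply Lemma~\ref{lem:IB}(ii) with $z=\sqrt{d-1}$ on the functions of mean zero. The spectral radius of $\Phi_1\Phi_2$ there is at most $(d-1)^{-1/2}=1/b$. Now use Theorem~\ref{thm:KS} with $r=2$.
\end{proof}

\begin{corollary}\label{cor:values}
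Fix $K\ge1$. The degree-$2K$ SoS values on $H$ satisfy the following, up to $o(1)$ as $n\to\infty$.
\begin{enumerate}[(i)]
\item Let $s$ be the largest integer with $s\le2\sqrt{d-1}$ and $s\equiv d\pmod2$. The value for the fraction of edges in a cut lies between
\[
\frac12+\frac{s}{2d}\qquad\text{and}\qquad\frac12+\frac{\sqrt{d-1}}{d}.
\]
The two bounds agree if $d=j^2+1$ with $j$ odd.
\item Let $s=\lfloor2\sqrt{d-1}\rfloor$. The value for the fraction of vertices in an independent set lies between
\[
\frac{s}{d+s}\qquad\text{and}\qquad\frac{2\sqrt{d-1}}{d+2\sqrt{d-1}}.
\]
The two bounds agree if $d=j^2+1$ for an integer $j$.
\item If $q-1$ divides $d$ and $q\ge1+d/(2\sqrt{d-1})$, the value for the fraction of edges properly colored by a $q$-coloring is $1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bounds are the eigenvalue bounds, which hold at degree two. For the lower bounds, apply Theorem~\ref{thm:Q} to
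\[
Q=\frac12\begin{pmatrix}d-s&d+s\\ d+s&d-s\end{pmatrix},\qquad
Q=\begin{pmatrix}0&d\\ s&d-s\end{pmatrix},\qquad
Q=\frac{d}{q-1}(\1\1^T-I).
\]
Their nontrivial eigenvalues are $-s$, $-s$ and $-d/(q-1)$, respectively. This proves (i) and (iii).

In (ii) the independence constraints must hold exactly. Start from a pseudo-expectation of degree $2K(d+1)$, let $x_v\in\{0,1\}$ indicate the first color, and put
\[
y_v=x_v\prod_{u\sim v}(1-x_u).
\]
Then $y_uy_v=0$ identically on every edge, and substitution gives a pseudo-expectation of degree $2K$ in $y$. The inequality $y_v\ge x_v-\sum_{u\sim v}x_ux_v$ involves only $d+1$ spins, so it holds under $\pE$. Averaging over $v$ gives the value at least $s/(d+s)-O(d\delta)$, and $\delta$ is arbitrary.
\end{proof}

For example, on a random $10$-regular graph, every fixed level of the hierarchy has limiting value exactly $4/5$ for the maximum cut and $3/8$ for the independence ratio.

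\section{Application: Two-coloring hypergraphs}\label{sec:app2}

A random $(d,3)$-biregular graph describes a $d$-regular $3$-uniform hypergraph. Two-coloring it is not-all-equal 3SAT without negations. For $d\ge14$, the smallest singular value of the incidence matrix \citep{BDH22} certifies that every coloring leaves a positive fraction of the triples monochromatic. This is the threshold $13.5$ found by \citet{DMOSS19} for the first level. Higher levels gain at most one unit of $d$.

\begin{corollary}
Let $3\le d\le12$ and $K\ge2$. On a random $(d,3)$-biregular graph, the degree-$2K$ SoS value for the fraction of non-monochromatic triples tends to $1$ in probability.
\end{corollary}

\begin{proof}
A state consists of a spin $x=\pm1$ and a role, majority or minority. Let $\nu_2$ be uniform on the six non-monochromatic triples, with their roles. Under $\nu_1$ the common spin is uniform. Independently of it, the number of minority roles is $\lfloor d/3\rfloor$ or $\lceil d/3\rceil$ with mean $d/3$, and their positions are uniform.

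Let $y$ be the indicator of the minority role, normalized to mean $0$ and variance $1$. The number of minority roles at a variable has variance $0$ if $3\mid d$, and $2/9$ otherwise. So two roles at a variable have correlation $-1/m$, where $m=d-1$ or $m=d$, respectively.

The functions $x,xy,y$ form an orthonormal basis of the functions of mean zero. In this basis
\[
\Phi_1=\operatorname{diag}\Bigl(1,-\frac1m,-\frac1m\Bigr),\qquad
\Phi_2=\begin{pmatrix}-1/3&-\sqrt2/3&0\\-\sqrt2/3&5/6&0\\0&0&-1/2\end{pmatrix}.
\]
The last eigenvalue of $\Phi_1\Phi_2$ is $1/(2m)$. Its upper block has trace $-(2m+5)/(6m)$ and determinant $1/(2m)$. Since $(2m+5)^2\le72m$ for $2\le m\le12$, both eigenvalues of this block have modulus $(2m)^{-1/2}\le(2(d-1))^{-1/2}=1/b$. Thus \eqref{eq:KS} holds, and Theorem~\ref{thm:KS}(ii) applies.
\end{proof}

\appendix
\section{List of symbols}

\begin{tabular}{cp{0.8\textwidth}}
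$T$, $\Gamma$ & biregular tree and its part-preserving automorphisms\\
$b$ & growth rate $\sqrt{(d_1-1)(d_2-1)}$\\
$B$, $W_0$ & non-backtracking matrix and the complement of its leading eigenvectors\\
$\St$, $\len$ & smallest subtree containing a set, and its number of edges\\
$\kappa$, $\E_\kappa$ & cumulant family and its linear functional\\
$M^\kappa$ & moment matrix in the basis of Wick products\\
$L$, $L'$ & range of $\kappa$, and $2KL$\\
$\cC_D$ & configurations of size at most $k$ and diameter at most $D$\\
$\Pi_D$ & projection onto the functions on $\cC_D$ that are constant on types\\
$\Phi_1$, $\Phi_2$ & transition matrices of a Markov process
\end{tabular}

\end{document}
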